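\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[pdfborder={0 0 0}]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{thm}[defin]{Theorem}
\newtheorem{lem}[defin]{Lemma}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{cor}[defin]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[defin]{Remark}
\newtheorem{quest}[defin]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ep}{\varepsilon}

\title[Toric manifolds without extremal metrics]{Toric manifolds without extremal metrics and a heat bath construction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct projective toric manifolds which have no extremal K\"ahler metric in any K\"ahler class.
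They exist in every dimension $n \ge 3$, while every toric surface has an extremal metric by a theorem of Wang and Zhou.
The proof rests on six explicit cones which force all moment polytopes to be close to an octahedron, where a mixture of six convex states destabilizes.
By coupling this example to a heat bath made of simplices of large dimension, we also obtain toric Fano manifolds with the same property.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Main results on non-existence}

Does every projective toric manifold admit an extremal K\"ahler metric in at least one K\"ahler class?
Wang and Zhou \cite{WZhou} proved that the answer is yes in dimension two.
We show that it is no in all higher dimensions, and that it remains no for toric Fano manifolds.
Our arguments take place on polytopes and follow the thermodynamical point of view of Inoue \cite{Ino}.
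We therefore start from the convex setup and the statements, and come to the K\"ahler geometry after that.

\subsubsection{Setup}

A \textit{system} $\cP = (P, d\mu, d\sigma)$ consists of a convex polytope $P \subset \R^n$ with non-empty interior, a positive multiple $d\mu$ of the Lebesgue measure, and a measure $d\sigma$ on $\partial P$ which is a positive multiple of the Lebesgue measure on each facet.
A \textit{state} is a non-negative piecewise affine convex function $u$ on $P$ with $\int_P u d\mu = \int_P d\mu$.
Its \textit{internal energy} and its \textit{barycenter} are
\[ U (u) := \frac{1}{\int_P d\mu} \int_{\partial P} u d\sigma, \qquad B (u) := \frac{1}{\int_P d\mu} \int_P x u d\mu. \]
We call $\cP$ \textit{unstable} if some state $u$ satisfies $B (u) = B (1)$ and $U (u) < U (1)$.
Equivalently, there is a piecewise affine convex function $g$ such that
\begin{equation}
\label{destabilizer}
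\int_P g \ell d\mu = 0 \text{ for every affine function } \ell, \qquad \int_{\partial P} g d\sigma < 0.
\end{equation}
(Take $g = u-1$, or conversely $u = 1 + tg$ with small $t > 0$.)
We call such $g$ a \textit{destabilizer}.
Instability is unchanged by affine isomorphisms and by multiplying $d\mu$ or $d\sigma$ by a positive constant.

Let $\Sigma$ be a smooth projective fan in $\R^n$, and let $\nu_1, \ldots, \nu_d \in \Z^n$ be the primitive generators of its rays.
For $h \in \R^d$ we put
\[ l_a (x) := \langle \nu_a, x \rangle + h_a, \qquad P (h) := \{ x \in \R^n ~|~ l_a (x) \ge 0 \text{ for all } a \}. \]
When $P (h)$ has non-empty interior, it defines a system $\cP (h)$: the measure $d\mu$ is the Lebesgue measure, and $d\sigma \wedge dl_a = \pm d\mu$ on $\{ l_a = 0 \}$.
We call $h$ \textit{ample} if the inner normal fan of $P (h)$ is $\Sigma$, and \textit{nef} if it is a limit of ample vectors.
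If $h$ is nef, then for each cone of $\Sigma$ there is a point of $P (h)$ at which $l_a$ vanishes for all generators $\nu_a$ of that cone.

\begin{defin}
The fan $\Sigma$ is \textit{totally unstable} if, for every nef $h$, either $P (h)$ is a point, or $P (h)$ has non-empty interior and $\cP (h)$ is unstable.
It is \textit{balanced} if $\sum_a \nu_a = 0$.
\end{defin}

\subsubsection{Main results}

Let $e_1, e_2, e_3$ be the standard basis of $\Z^3$.
For an integer $M$, we put
\[ v := (1, 1, M+1), \qquad w := (-1, -1, 1-M) \]
and consider the six cones
\begin{equation}
\label{six cones}
\begin{gathered}
\mathrm{cone} (-e_3, -e_1), \quad \mathrm{cone} (-e_3, -e_2), \quad \mathrm{cone} (-e_3, e_1, e_2), \\
\mathrm{cone} (e_3, -e_2, v), \quad \mathrm{cone} (e_3, -e_1, v), \quad \mathrm{cone} (e_3, w).
\end{gathered}
\end{equation}

\begin{thm}
\label{main convex}
Let $M \ge 10^6$.
\begin{enumerate}
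\item (Instability) Every smooth projective fan in $\R^3$ which has the cones \eqref{six cones} among its cones is totally unstable.
\item (Existence) Such fans exist, and there are balanced ones.
\end{enumerate}
\end{thm}

This combines Theorem \ref{instability} with Propositions \ref{existence} and \ref{balanced}.
An explicit fan is given in Remark \ref{explicit}.
We have not tried to optimize the bound on $M$.
In geometric terms we get the following.

\begin{thm}
\label{main toric}
For every $n \ge 3$, there is a projective toric manifold of dimension $n$ which admits no extremal K\"ahler metric in any K\"ahler class.
\end{thm}

The range of $n$ is optimal by \cite{WZhou}.
In section \ref{Heat bath construction} we attach a heat bath to a balanced, totally unstable fan.
This makes the anticanonical class ample while preserving the instability of all K\"ahler classes.

\begin{thm}
\label{main Fano}
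For every sufficiently large $n$, there is a toric Fano manifold of dimension $n$ which admits no extremal K\"ahler metric in any K\"ahler class.
\end{thm}

In both theorems the metrics are not assumed to be torus invariant, and the classes are not assumed to be rational.

\subsection{Background in K\"ahler geometry}

\subsubsection{Extremal metric and polytope}

A K\"ahler metric is \textit{extremal} if the gradient of its scalar curvature is a holomorphic vector field.
Let $X$ be the toric manifold of $\Sigma$, with its compact torus $T$.
The K\"ahler classes of $X$ correspond to the polytopes $P (h)$ with $h$ ample, up to translation.
We call these the \textit{ample polytopes} of $X$.
The manifold $X$ is Fano if and only if $(1, \ldots, 1)$ is ample (see \cite{CLS}).
The only analytic input of this article is the following known obstruction.

\begin{prop}[Calabi, Abreu, Donaldson]
\label{obstruction}
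If $h$ is ample and $\cP (h)$ is unstable, then the corresponding K\"ahler class contains no extremal metric.
\end{prop}

\begin{proof}
By \cite{Cal}, an extremal metric is invariant under a maximal compact subgroup of $\mathrm{Aut}^0 (X)$.
After pulling it back by an element of $\mathrm{Aut}^0 (X)$, we may assume it is $T$-invariant.
Its scalar curvature $s$ is then an affine function on $P = P (h)$ by \cite{Abr}.
Let $(\phi^{ij})$ be the inverse Hessian of its symplectic potential.
With the normalization of $s$ in \cite{Don}, the integration by parts formula of that paper reads
\[ \int_{\partial P} g d\sigma - \int_P s g d\mu = \int_P \sum_{i,j} \phi^{ij} \partial_i \partial_j g \, d\mu \]
for smooth $g$.
Hence the left hand side is non-negative for smooth convex $g$, and by mollification for piecewise affine convex $g$.
This is incompatible with \eqref{destabilizer}.
\end{proof}

If $h$ is rational, we can approximate a destabilizer by a rational one.
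So the manifolds of Theorems \ref{main toric} and \ref{main Fano} are relatively K-unstable in the sense of \cite{Sze1} for every polarization.

\subsubsection{Mixture and heat bath}

Inoue \cite{Ino} studies the non-archimedean $\mu$-entropy by regarding a log convex function on $P$ as a probability density and its boundary integral as an energy.
We use none of his theorems, but two of his ideas guide our proofs.

The first is that states can be mixed and that the energy is affine under mixture.
Since the barycenter is affine too, we can look for states of low energy near each vertex separately and then mix them to adjust the barycenter.
In this way we never have to compute the extremal vector field, which depends on the K\"ahler class.

The second is to study a composite system through its marginals, letting one part grow into a heat bath.
In \cite{Ino} the composite system is a product and the bath fixes the temperature of the small part.
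Our bath is coupled to the support numbers $h$ of the small part, and it holds them nearly constant.

\subsubsection{Related works}

We list the closest results known to us.

$\bullet$ \textit{Existence in some K\"ahler class}

Besides toric surfaces \cite{WZhou}, all Bott manifolds admit extremal metrics \cite{BCT}.
Blowing up torus fixed points of an extremal toric manifold gives another one \cite{APS}.
These constructions work near the boundary of the K\"ahler cone, where our examples are also unstable.
Some other existence problems are unobstructed in the toric case.
Every toric Fano manifold has a K\"ahler--Ricci soliton \cite{WZhu}, and every toric K\"ahler class contains a metric of positive scalar curvature \cite{Sha}.

$\bullet$ \textit{Non-existence in a given K\"ahler class}

Donaldson \cite{Don} found unstable polarized toric surfaces by using edges of very small boundary measure, a device which we also use.
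Wang and Zhou \cite{WZhou} gave an unstable Delzant polygon with nine sides, and Delcroix and Mohammadi \cite{DM} treat octagons by a numerical search.
Hwang, Sato and Yotsutani \cite{HSY} answered a question of Mabuchi with toric Fano manifolds of dimension at least ten which have no extremal metric in the first Chern class.
Theorem \ref{main Fano} excludes all classes at once, at the price of a much larger dimension.
The study of unstable toric varieties in \cite{Sze2, LSY} and Liu's non-toric counterexample \cite{Liu} to the Yau--Tian--Donaldson conjecture also concern a fixed polarization.

$\bullet$ \textit{Non-existence in every K\"ahler class}

The first examples are due to Levine \cite{Lev}.
They are obstructed by their automorphism groups and are not toric.
To our knowledge, no toric example was known.

$\bullet$ \textit{Constructions of fans}

Adding up convexity inequalities to constrain the nef cone goes back to Oda's non-projective threefold \cite{Oda}.
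Fujino and Sato \cite{FS} constructed projective toric manifolds on which every nontrivial nef line bundle is big.
Proposition \ref{rigidity} is a quantitative statement of this kind.
The way we raise the dimension in section \ref{Heat bath construction} is the simplicial wedge construction of \cite{BBCG, CP}.

\section{Convex analysis near an octahedron}

In this section $M \ge 10^6$, $\ep := 2 \cdot 10^{-5}$, and $\Sigma$ is a smooth projective fan containing the cones \eqref{six cones}.

\subsection{Rigidity estimates}

\subsubsection{The octahedron}

We use the linear functions
\[ z_0 := M x_3, \quad z_1 := x_1, \quad z_2 := x_2, \quad z_3 := -z_0 - z_1 - z_2, \]
so that
\begin{equation}
\label{v and w}
\langle v, x \rangle = -z_3 + \frac{z_0}{M}, \qquad \langle w, x \rangle = z_3 + \frac{z_0}{M}.
\end{equation}
Distances are measured in the norm $\max_i |z_i|$.
Its unit ball $O$ is an octahedron, whose vertices are the six points with two coordinates equal to $1$ and two equal to $-1$.
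We replace $d\mu$ by its multiple $dz := M d\mu = dz_1 dz_2 dz_3$, for which $O$ has volume $16/3$.
In the coordinates $(z_1, z_2)$, the facets $O \cap \{ z_0 = \pm 1 \}$ are right triangles with legs of length $2$.

If a compact convex set $K$ has a point within distance $s < 1$ of each vertex of $O$, then $O \subset K + s O$.
Comparing support functions, we get
\begin{equation}
\label{cancellation}
(1-s) O \subset K.
\end{equation}

\subsubsection{Shape of nef polytopes}

\begin{prop}
\label{rigidity}
Let $h$ be nef, and suppose $P = P (h)$ is not a point.
After a translation and a dilation, the following hold.
\begin{enumerate}
\item $(1-\ep) O \subset P \subset (1+\ep) O$ and $z_0 (P) = [-1, 1]$.
\item On each face $P \cap \{ z_0 = \pm 1 \}$ we have $d\sigma = dz_1 dz_2$, and its mass is at least $2 - 4\ep$.
\item The rest of $\partial P$ has $\sigma$-mass less than $25/M$.
\end{enumerate}
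\end{prop}

\begin{proof}
Let $\overline{z}_i$ and $\underline{z}_i$ be the maximum and the minimum of $z_i$ on $P$, and put
\[ \delta := \frac{\overline{z}_0 - \underline{z}_0}{M}, \qquad \Delta_{ij} := \overline{z}_i + \overline{z}_j + \underline{z}_k + \underline{z}_l \quad \text{for } \{ i,j,k,l \} = \{ 0,1,2,3 \}. \]
By \eqref{v and w}, a point of $P$ minimizing $v$ has $z_3 \ge \overline{z}_3 - \delta$, and a point minimizing $w$ has $z_3 \le \underline{z}_3 + \delta$.
Thus the six cones, in the order of \eqref{six cones}, give six points of $P$ with the properties on the left below.
The inequalities on the right follow from $\sum_i z_i = 0$.
\[
\begin{array}{lll@{\qquad}l}
z_0 = \overline{z}_0, & z_1 = \overline{z}_1, & & \Delta_{01} \le 0, \\
z_0 = \overline{z}_0, & z_2 = \overline{z}_2, & & \Delta_{02} \le 0, \\
z_0 = \overline{z}_0, & z_1 = \underline{z}_1, & z_2 = \underline{z}_2, & \Delta_{03} \ge 0, \\
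z_0 = \underline{z}_0, & z_2 = \overline{z}_2, & z_3 \ge \overline{z}_3 - \delta, & \Delta_{23} \le \delta, \\
z_0 = \underline{z}_0, & z_1 = \overline{z}_1, & z_3 \ge \overline{z}_3 - \delta, & \Delta_{13} \le \delta, \\
z_0 = \underline{z}_0, & & z_3 \le \underline{z}_3 + \delta, & \Delta_{12} \ge -\delta.
\end{array}
\]
The three sums $\Delta_{01} + \Delta_{23}$, $\Delta_{02} + \Delta_{13}$ and $\Delta_{03} + \Delta_{12}$ all equal $S := \sum_i (\overline{z}_i + \underline{z}_i)$.
Therefore $|S| \le \delta$, and then
\[ |\Delta_{0k}| \le 2\delta, \quad |\Delta_{ik}| \le \delta \qquad \text{for distinct } i, k \in \{ 1,2,3 \}. \]
Since $\Delta_{ik} - \Delta_{0k} = (\overline{z}_i - \underline{z}_i) - (\overline{z}_0 - \underline{z}_0)$, each width $\overline{z}_i - \underline{z}_i$ is within $3\delta$ of $\overline{z}_0 - \underline{z}_0$.
If $\overline{z}_0 = \underline{z}_0$, all widths would vanish and $P$ would be a point.
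So we may dilate to get $\overline{z}_0 - \underline{z}_0 = 2$, and translate to get $\overline{z}_i + \underline{z}_i = 0$ for $i = 0,1,2$.
Then $\delta = 2/M$ and $\overline{z}_3 + \underline{z}_3 = S$, so that
\[ |\overline{z}_i - 1| \le 2\delta, \quad |\underline{z}_i + 1| \le 2\delta \qquad (i = 0, \ldots, 3). \]
In particular $P \subset (1+\ep) O$.

Each of our six points has two coordinates which are both at least $1 - 3\delta$, or both at most $-1 + 3\delta$.
In the first case the other two coordinates lie in $[-1 - 2\delta, -1 + 8\delta]$, and the second case is symmetric.
Hence the point in the row of $\Delta_{ij}$ is within $8\delta < \ep$ of the vertex $z_i = z_j = 1$ of $O$.
Now (1) follows from \eqref{cancellation}.

The faces $z_0 = \pm 1$ have normals $\mp e_3$, so $d\sigma = dz_1 dz_2$ there.
Each of them contains three of the six points.
These span a triangle of area at least $\frac{1}{2} ((2-2\ep)^2 - (2\ep)^2) = 2 - 4\ep$, which proves (2).

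Any other facet has a normal $(\alpha, \beta, \gamma) \in \Z^3$ with $(\alpha, \beta) \neq 0$.
In the Euclidean coordinates $(z_0, z_1, z_2)$, the corresponding linear function $\alpha z_1 + \beta z_2 + \gamma z_0/M$ has gradient of length at least $1$.
Since $d\mu = dz_0 dz_1 dz_2/M$, the measure $d\sigma$ on this facet is at most $1/M$ times the Euclidean area.
The convex body $P$ lies in a cube of side $2 + 2\ep$, so its surface area is less than $25$.
This proves (3).
\end{proof}

\subsection{Destabilization by mixture}

\subsubsection{Mixture of states}

\begin{lem}
\label{mixture}
Let $u_1, \ldots, u_r$ be states of a system with $U (u_k) < U (1)$ for all $k$.
If $B (1)$ lies in the convex hull of the points $B (u_k)$, then the system is unstable.
\end{lem}

\begin{proof}
Write $B (1) = \sum_k \lambda_k B (u_k)$ as a convex combination.
Then $u = \sum_k \lambda_k u_k$ is a state with $B (u) = B (1)$ and $U (u) = \sum_k \lambda_k U (u_k) < U (1)$.
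\end{proof}

\subsubsection{Six states of low energy}

Almost all the boundary measure sits on the two faces $z_0 = \pm 1$.
At each vertex of $O$ there is a facet which, near that vertex, touches these faces only at the vertex itself.
We place a thin state along this facet.

\begin{thm}
\label{instability}
The fan $\Sigma$ is totally unstable.
\end{thm}

\begin{proof}
Let $P$ be normalized as in Proposition \ref{rigidity}.
It has non-empty interior, and
\begin{equation}
\label{uniform energy}
U (1) \ge \frac{4 - 8\ep}{\frac{16}{3} (1+\ep)^3} > 0.74.
\end{equation}
To the vertex $o = (-1,-1,1,1)$ of $O$ we attach the convex function
\[ f := \max \{ z_2 + z_3 - 14 z_1 - \tfrac{31}{2}, 0 \}. \]

For $r = 1 \pm \ep$, put $p := r + z_1$, $t := (r - z_2) + (r - z_3)$ and $\kappa := 16 r - \frac{31}{2}$.
Then $f = \max \{ \kappa - t - 14 p, 0 \}$ and $r + z_0 = t - p$.
The part of $rO$ where $f > 0$ is therefore given by
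\[ z_2 \le r, \quad z_3 \le r, \quad 0 \le p \le t, \quad t + 14 p < \kappa. \]
Taking $r = 1+\ep$, we see that $f < 0.51$ on $P$ and that the support of $f|_P$ is within distance $0.51$ of $o$.
In particular $f$ vanishes on the face $z_0 = 1$.

Now take $r = 1-\ep$.
The measure $dz$ pushes forward to $t \, dt \, dp$ on the triangle with vertices $(t,p) = (0,0), (\kappa, 0), (\frac{\kappa}{15}, \frac{\kappa}{15})$.
Integrating $t (\kappa - t - 14p)$ over this triangle, we get
\[ \int_P f dz \ge \int_{rO} f dz = \frac{16 \kappa^4}{5400} = \frac{(1 - 32\ep)^4}{5400} > 1.84 \cdot 10^{-4}. \]

On the face $z_0 = -1$ of $P$ we have $z_1 = 1 - z_2 - z_3$ and $z_2, z_3 \le 1+\ep$.
With $t = 2 + 2\ep - z_2 - z_3$, the integral of $f$ over this face is thus at most
\[ \int_0^\infty t \max \{ \tfrac{1}{2} + 30 \ep - 15 t, 0 \} dt = \frac{(1 + 60\ep)^3}{10800} < 0.93 \cdot 10^{-4}. \]
By Proposition \ref{rigidity} (3), the rest of $\partial P$ contributes less than $0.51 \cdot 25/M < 0.13 \cdot 10^{-4}$.
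So the state $u_o$ proportional to $f$ satisfies
\begin{equation}
\label{low energy}
U (u_o) = \frac{\int_{\partial P} f d\sigma}{\int_P f dz} < \frac{1.06}{1.84} < 0.6.
\end{equation}

The permutations of $z_1, z_2, z_3$ and the map $z \mapsto -z$ generate a group which is transitive on the vertices of $O$.
It preserves $dz$ and the three properties in Proposition \ref{rigidity}, which are all we have used.
Hence for every vertex $o$ of $O$ there is a state $u_o$ satisfying \eqref{low energy} whose barycenter is within $0.51$ of $o$.
By \eqref{cancellation}, the convex hull of these barycenters contains $0.49 \, O$.
On the other hand, $P$ contains the centrally symmetric set $(1-\ep) O$ and lies in $(1+\ep) O$, so the norm of $B (1)$ is at most
\[ (1+\ep) \Big( 1 - \frac{(1-\ep)^3}{(1+\ep)^3} \Big) < 0.01. \]
We conclude by \eqref{uniform energy} and Lemma \ref{mixture}.
\end{proof}

\section{Toric manifolds without extremal metrics}

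\subsection{Construction of fans}

We use toric resolution of singularities in the following form \cite[Theorem 11.1.9]{CLS}: the normal fan of a rational polytope has a smooth projective refinement which contains every smooth cone of the original fan.

\subsubsection{Existence}

\begin{prop}
\label{existence}
For $M \ge 10^6$, there is a smooth projective fan containing the cones \eqref{six cones}.
\end{prop}

\begin{proof}
Put $s := 1/M$ and consider the rational polytope
\[ O_M := \{ |z_0| \le 1, ~ |z_1| \le 1, ~ |z_2| \le 1, ~ |z_3| \le 1 + s z_0 \}. \]
By \eqref{v and w}, its inner normals are $\pm e_1, \pm e_2, \pm e_3, v, w$.
It contains the six points
\begin{equation}
\label{six points}
\begin{gathered}
(1, 1, -1 + \tfrac{s}{2}, -1 - \tfrac{s}{2}), \quad (1, -1 + \tfrac{s}{2}, 1, -1 - \tfrac{s}{2}), \quad (1,-1,-1,1), \\
(-1, -1+s, 1, 1-s), \quad (-1, 1, -1+s, 1-s), \quad (-1, 1 - \tfrac{s}{2}, 1 - \tfrac{s}{2}, -1+s),
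\end{gathered}
\end{equation}
written as $(z_0, z_1, z_2, z_3)$.
At each of them, the inequalities which hold with equality are exactly those given by the generators of the corresponding cone in \eqref{six cones}.
So these cones belong to the normal fan of $O_M$.
Each is generated by a part of a basis of $\Z^3$, so it survives in the resolution.
\end{proof}

\begin{rem}
\label{explicit}
The polytope $O_M$ is simple with twelve vertices.
Its singular normal cones are $\mathrm{cone} (e_1, e_2, v)$, $\mathrm{cone} (e_1, -e_2, v)$ and $\mathrm{cone} (-e_1, e_2, v)$.
They are resolved by the successive star subdivisions at $(1,1,j)$ for $j = 1, \ldots, M$, and at $(1,0,j)$ and $(0,1,j)$ for $j = M, \ldots, 1$.
The resulting threefold has Picard number $3M+5$.
\end{rem}

\subsubsection{Balanced fans}

The following is needed only in section \ref{Heat bath construction}.

\begin{prop}
\label{balanced}
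The fan in Proposition \ref{existence} can be chosen balanced.
\end{prop}

\begin{proof}
We first make the fan contain a pair of opposite maximal cones.
Neither $(1,1,1)$ nor its negative lies in any of the three maximal cones in \eqref{six cones}.
Every open cone contains a basis of $\Z^3$.
So there is a smooth three-dimensional cone $\tau$ such that the generators of $\pm \tau$ are interior to the normal cones of two vertices $x_\pm$ of $O_M$ which are not among the points \eqref{six points}.
Choose rational interior points $x'_\pm$ of $O_M$ very close to $x_\pm$, and intersect $O_M$ with the translated dual cones $x'_\pm \pm \tau^\vee$.
This changes $O_M$ only near $x_\pm$ and creates vertices $x'_\pm$ with normal cones $\pm \tau$.
After resolution, we have a smooth projective fan containing $\pm \tau$ and the cones \eqref{six cones}.

For a smooth maximal cone $\tau'$, let $\beta (\tau')$ be the sum of its generators.
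By blowing up $\tau'$ we mean the star subdivision at $\beta (\tau')$.
It preserves smoothness and projectivity, and removes no cone other than $\tau'$.
Let $\cD (\tau)$ be the set of possible changes of $\sum_a \nu_a$ under iterated blow-ups inside $\tau$ and $-\tau$.
It suffices to show that $\cD (\tau) = \Z^3$.

Clearly $0, \pm \beta (\tau) \in \cD (\tau)$.
Opposite blow-ups in $\tau$ and $-\tau$ cancel.
Hence, if $\tau_1, \ldots, \tau_k$ are distinct maximal cones of an iterated blow-up of $\tau$, then
\[ \cD (\tau_1) + \cdots + \cD (\tau_k) \subset \cD (\tau). \]
Let $p, q, r$ generate $\tau$ and put $r_j := r + j (p+q)$.
Blowing up $\mathrm{cone} (p, q, r_j)$ for $j = 0, 1, \ldots$ produces arbitrarily many pairs $\mathrm{cone} (p, r_j, r_{j+1})$, $\mathrm{cone} (q, r_j, r_{j+1})$, whose vectors $\beta$ differ by $p - q$.
Thus $\cD (\tau)$ contains all integer multiples of the difference of any two generators.

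Now let $\tau_1, \tau_2, \tau_3$ be the cones obtained by blowing up $\tau$ once.
Applying the last statement to them, we see that $\cD (\tau)$ contains
\[ \Lambda := \Z (q+r) + \Z (r+p) + \Z (p+q). \]
This is the lattice of vectors whose coordinates in the basis $p, q, r$ have even sum.
The generators of each $\tau_i$ have odd sum.
So the corresponding lattice for $\tau_1$ is again $\Lambda$, while $\beta (\tau_2) \notin \Lambda$.
Therefore $\cD (\tau) \supset \cD (\tau_1) + \cD (\tau_2) \supset \Lambda + \{ 0, \beta (\tau_2) \} = \Z^3$.
\end{proof}

\subsection{Consequences on extremal metrics}

\begin{lem}
\label{product}
Let $X, X'$ be projective toric manifolds.
If every ample polytope of $X$ gives an unstable system, then the same holds for $X \times X'$.
\end{lem}

\begin{proof}
An ample polytope of $X \times X'$ is a product $P \times P'$ of ample polytopes.
Let $g$ be a destabilizer on $P$, viewed as a function on $P \times P'$.
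It is still orthogonal to affine functions, and its boundary integral is
\[ \int_{P'} d\mu' \int_{\partial P} g d\sigma + \int_{\partial P'} d\sigma' \int_P g d\mu = \int_{P'} d\mu' \int_{\partial P} g d\sigma < 0. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main toric}]
Let $X$ be the toric threefold of a fan in Proposition \ref{existence}.
By Theorem \ref{instability}, Lemma \ref{product} and Proposition \ref{obstruction}, the manifold $X \times \mathbb{P}^{n-3}$ has no extremal metric.
\end{proof}

\section{Heat bath construction}
\label{Heat bath construction}

Any projective toric manifold can be turned into a Fano manifold of higher dimension by giving large multiplicities to its facets.
The original polytope then appears as a subsystem $P (h-y)$, whose support numbers fluctuate with new variables $y$.
These fluctuations contribute to the energy and may cancel the instability.
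We add $J$ further large simplices which push $y$ towards $0$.
The contribution of the fluctuations then becomes $O (1/J)$, uniformly in the K\"ahler class.

\subsection{Multiplicities and marginals}

Let $W$ be a projective toric manifold with an ample polytope $Q = \{ q ~|~ l_\alpha (q) \ge 0 \}$.
Assign an integer $m_\alpha \ge 1$ to each facet and put
\[ Q^{(m)} := \Big\{ (q, s) ~\Big|~ s_{\alpha i} \ge 0 ~ (1 \le i \le m_\alpha), ~ \sum_i s_{\alpha i} = l_\alpha (q) \Big\}. \]
We take $q$ and the $s_{\alpha i}$ with $i \ge 2$ as lattice coordinates.
We also put
\[ V := \prod_\alpha l_\alpha^{m_\alpha - 1}, \qquad E := \sum_\alpha \frac{m_\alpha (m_\alpha - 1)}{l_\alpha}. \]

\begin{lem}
\label{wedge}
The polytopes $Q^{(m)}$ are, up to translation, exactly the ample polytopes of a projective toric manifold $W^{(m)}$.
Moreover,
\begin{enumerate}
\item $W^{(m)}$ is Fano if some $Q$ has a point at which $l_\alpha = m_\alpha$ for all $\alpha$;
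\item the system on $Q^{(m)}$ is unstable if there is a piecewise affine convex function $g$ on $Q$, orthogonal to affine functions in $L^2 (V d\mu)$, with
\[ \sum_{\alpha : m_\alpha = 1} \int_{Q \cap \{ l_\alpha = 0 \}} g V d\sigma + \int_Q g E V d\mu < 0. \]
\end{enumerate}
\end{lem}

\begin{proof}
At a point $(q, s)$, at most $\# \{ \alpha ~|~ l_\alpha (q) = 0 \} + \sum_\alpha (m_\alpha - 1)$ of the functions $s_{\alpha i}$ vanish.
Hence $(q, s)$ is a vertex exactly when $q$ is a vertex of $Q$ and, for each $\alpha$ with $l_\alpha (q) > 0$, only one $s_{\alpha i}$ is positive.
At a vertex, the differentials of the vanishing functions generate the $dl_\alpha$ with $l_\alpha (q) = 0$, hence all $dl_\alpha$, and hence all $ds_{\alpha i}$.
So the normal fan is smooth and does not depend on $Q$.
Conversely, a polytope with this fan can be translated so that the inequalities for $i \ge 2$ read $s_{\alpha i} \ge 0$.
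The face on which all of these vanish is an ample polytope $Q$ of $W$, and the polytope is $Q^{(m)}$.

In case (1), there is a point with all $s_{\alpha i} = 1$, so $W^{(m)}$ is Fano.

For (2), note that the fibre over $q$ is a product of simplices.
The $\alpha$-th simplex has volume $l_\alpha^{m_\alpha - 1}/(m_\alpha - 1)!$.
If $m_\alpha \ge 2$, each of its $m_\alpha$ facets has $(m_\alpha - 1)/l_\alpha$ times this volume.
Thus the displayed expression is a positive multiple of $\int_{\partial Q^{(m)}} g d\sigma$.
The fibre average of $s_{\alpha i}$ is the affine function $l_\alpha/m_\alpha$, so $g$ is orthogonal to all affine functions on $Q^{(m)}$.
\end{proof}

\subsection{The composite system}

From now on, $Z$ is the toric manifold of a balanced, totally unstable fan in $\R^n$ with generators $\nu_1, \ldots, \nu_d$.
It is not a projective space, so $d \ge n+2 \ge 4$.
We fix an ample vector $c \in \Z^d$ with all $c_a \ge 1$.

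\subsubsection{Construction}

Let $W := Z^{(2, \ldots, 2)}$.
Its ample polytopes are given in $\R^n \times \R^d$ by
\[ y_a \ge 0, \qquad t_a := \langle \nu_a, x \rangle + h_a - y_a \ge 0 \qquad (a = 1, \ldots, d). \]
Since the fan is balanced, the function
\[ \rho := \sum_a t_a = \sum_a h_a - \sum_a y_a \]
does not depend on $x$.
The face $\{ t_1 = \cdots = t_d = 0 \}$ is a copy of $P (h)$, and it meets the facet $\{ y_1 = 0 \}$.

Let $J \ge 2$.
We blow up this face, which creates a facet $\{ b_0 = 0 \}$.
We next blow up $\{ b_0 = y_1 = 0 \}$, which creates $\{ b_1 = 0 \}$.
For $j = 2, \ldots, J$ we then blow up $\{ b_0 = b_{j-1} = 0 \}$, which creates $\{ b_j = 0 \}$.
Call the result $\pi : W_J \to W$.
The new facet functions have the form
\[ b_0 = \rho - \epsilon_0, \qquad b_j = j \rho + y_1 - \epsilon_j \quad (1 \le j \le J) \]
with constants $\epsilon_j$.

Put $\gamma_j := J + (J-1) + \cdots + (J-j+1)$.
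For a large integer $R$, we define $X_{J,R} := W_J^{(m)}$ by the multiplicities
\begin{equation}
\label{multiplicities}
m (t_a) = 1, \quad m (y_a) = R c_a, \quad m (b_0) = d-1, \quad m (b_j) = R c_1 + j (d-1) - \gamma_j.
\end{equation}

\begin{prop}
\label{Fano}
For fixed $J$ and large $R$, the manifold $X_{J,R}$ is Fano.
\end{prop}

\begin{proof}
Take $h_a = R c_a + 1$, $\epsilon_0 = 1$ and $\epsilon_j = j + \gamma_j$.
At the point $(x, y) = (0, Rc)$ we have $\rho = d$, and each facet function equals its multiplicity.
By Lemma \ref{wedge} (1), it remains to show that these data are ample on $W_J$.

They define a divisor $R \pi^* H + D$, where $H$ is ample on $W$ and $D$ is independent of $R$.
So it suffices to see that $D$ is $\pi$-ample, which we check on the orthant at each vertex of the face $\{ t = 0 \}$.
If the vertex is not on $\{ y_1 = 0 \}$, only the cut $\rho \ge 1$ occurs, and it gives the first blow-up.
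Otherwise $t_1, \ldots, t_d, y_1$ are among the coordinates of the orthant.
Up to a product factor, the truncated orthant is then a bundle of simplices over the plane region
\[ \rho \ge 1, \qquad y_1 \ge 0, \qquad y_1 \ge \gamma_j - j (\rho - 1) \quad (1 \le j \le J). \]
The line $b_j = 0$ bounds this region for $J - j \le \rho - 1 \le J - j + 1$.
So its edges are given by $y_1, b_1, \ldots, b_J, b_0$ in this order, as in the fan of $W_J$.
\end{proof}

\subsubsection{K\"ahler classes}

The next lemma says that the bath cannot be detached from the subsystem by changing the K\"ahler class.
We introduce the compact set
\[ \cK := \Big\{ h \in \R^d ~\Big|~ h \text{ is nef}, ~ h_a \ge 0, ~ \sum_a h_a = 1 \Big\}. \]

\begin{lem}
\label{classes}
Up to translation and dilation, every ample polytope of $W_J$ has the form
\[ Q = \{ (x, y) ~|~ y \in \cB_\theta, ~ x \in P (h-y) \} \]
with $h \in \cK$ and $\theta \in [1/d, 1]^{J+1}$.
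Here $\cB_\theta \subset \R^d$ is defined by $y_a \ge 0$ and
\[ b_0 = \theta_0 - \sum_a y_a \ge 0, \qquad b_j = j \Big( \theta_j - \sum_a y_a \Big) + y_1 \ge 0 \quad (1 \le j \le J). \]
\end{lem}

\begin{proof}
We translate $Q$ so that its facet functions are $y_a, t_a, b_j$ as above, for some $h$ and $\epsilon_j$.
The face $\{ y = 0 \}$ is not touched by the blow-ups, so $h$ is ample for $Z$.
A translation in $x$ and a dilation give $h \in \cK$, and then $\rho = 1 - \sum_a y_a$.
Put $\theta_0 := 1 - \epsilon_0$ and $\theta_j := 1 - \epsilon_j/j$.
Each $b_j$ vanishes somewhere on $Q$, where $\rho, y_1 \ge 0$.
Thus $\epsilon_j \ge 0$ and $\theta_j \le 1$.

Let $x$ be a vertex of $P (h)$ with $l_1 (x) = 0$.
As $\sum_a l_a = 1$, there is $a \neq 1$ with $l_a (x) \ge 1/d$.
Let $y_a = l_a (x)$ and let the other components of $y$ be zero.
Then $(x, y)$ is a vertex of the polytope of $W$ at which only $n+1 < d$ of the functions $t_1, \ldots, t_d$ vanish.
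Its normal cone is not subdivided by the blow-ups, so it is a vertex of $Q$.
Evaluating $b_j \ge 0$ there gives $\theta_j \ge 1/d$ for all $j$.
\end{proof}

For the multiplicities \eqref{multiplicities}, the functions $V$ and $E$ of Lemma \ref{wedge} depend only on $y \in \cB_\theta$.

\subsection{Thermodynamical limit}

In what follows, $C$ denotes positive constants depending only on $Z$ and $c$.
Constants $C_J$ may also depend on $J$.

\subsubsection{The subsystem}

For $h \in \cK$ the polytope $P (h)$ is not a point, since each $l_a$ vanishes somewhere on it and $\sum_a l_a = 1$.
So it has non-empty interior and is unstable.
Let $\cK_r$ be the closed $r$-neighbourhood of $\cK$.
We fix a ball containing $P (k)$ for all $k \in \cK_1$, and write $\| \varphi \|_{\mathrm{Lip}}$ for the sum of the supremum norm and the Lipschitz constant of $\varphi$ on this ball.
We put
\[ I_\varphi (k) := \int_{P (k)} \varphi d\mu. \]

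\begin{lem}
\label{subsystem}
There are $r, \eta > 0$ with the following properties.
\begin{enumerate}
\item On $\cK_{2r}$ we have $I_1 \ge 1/C$.
The function $I_\varphi$ has $C^{1,1}$-norm at most $C \| \varphi \|_{\mathrm{Lip}}$ there, and $\sum_a \partial_a I_\varphi (k) = \int_{\partial P (k)} \varphi d\sigma$.
\item For every $k \in \cK_r$, the system $\cP (k)$ has a destabilizer $f$, defined on $\R^n$, with $\| f \|_{\mathrm{Lip}} \le 1$ and $\int_{\partial P (k)} f d\sigma \le -\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
The lower bound on $I_1$ holds for small $r$ by compactness.
The derivative $\partial_a I_\varphi (k)$ is the integral of $\varphi d\sigma$ over $P (k) \cap \{ l_a = 0 \}$.
An inequality $l_b \ge 0$ with $\nu_b = -\nu_a$ holds on the whole hyperplane $\{ l_a = 0 \}$, because $P (k)$ has non-empty interior.
Every other inequality cuts this hyperplane in a half space which moves by a translation depending linearly on $k$.
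So the integral is Lipschitz in $k$, and (1) follows.

Let $h \in \cK$ and let $g$ be a destabilizer of $\cP (h)$.
For $k$ near $h$, subtract from $g$ its orthogonal projection to affine functions in $L^2 (P (k))$.
By (1), the boundary integral of the result is continuous in $k$, so it stays negative.
We get (2) by covering $\cK$ with finitely many such neighbourhoods and decreasing $r$.
\end{proof}

\subsubsection{Equilibrium of the bath}

The entropy and the energy of the bath are, to leading order in $R$,
\begin{align*}
\Phi_\theta &:= \lim_{R \to \infty} \frac{\log V}{R} = \sum_a c_a \log y_a + c_1 \sum_{j=1}^J \log b_j, \\
\Psi_\theta &:= \lim_{R \to \infty} \frac{E}{R^2} = \sum_a \frac{c_a^2}{y_a} + \sum_{j=1}^J \frac{c_1^2}{b_j}.
\end{align*}

\begin{lem}
\label{bath}
For large $J$ and all $\theta \in [1/d, 1]^{J+1}$, the function $\Phi_\theta$ has a critical point $y (\theta)$ in the interior of $\cB_\theta$.
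At this point we have
\[ \frac{1}{CJ} \le y_a \le \frac{C}{J}, \qquad b_0 \ge \frac{1}{2d}, \qquad b_j \ge \frac{j}{2d} \quad (j \ge 1), \]
\[ -\nabla^2 \Phi_\theta \ge \frac{J^2}{C} \mathrm{Id}, \qquad |\nabla^2 \Psi_\theta| \le C J^3. \]
\end{lem}

\begin{proof}
The set where all $y_a$ and $b_1, \ldots, b_J$ are positive is bounded and convex, and $\Phi_\theta$ tends to $-\infty$ at its boundary.
At the maximum point we have
\[ \frac{c_a}{y_a} = c_1 \sum_{j=1}^J \frac{j - \delta_{a1}}{b_j}, \]
where $\delta_{a1}$ is the Kronecker symbol.
Since $b_j \le j$, the sum is at least $(J-1)/2$, and hence $y_a \le C/J$.
For large $J$ this gives $\sum_a y_a \le 1/(2d)$, which implies the lower bounds on $b_0$ and $b_j$.
The sum is then at most $2dJ$, so $y_a \ge 1/(CJ)$.
The last two estimates follow from $-\nabla^2 \Phi_\theta \ge \mathrm{diag} (c_a/y_a^2)$ and from differentiating $\Psi_\theta$ twice.
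\end{proof}

\subsubsection{Instability of the composite system}

\begin{thm}
\label{heat bath}
Let $J$ be sufficiently large, and let $R$ be sufficiently large depending on $J$.
Then every ample polytope of $X_{J,R}$ gives an unstable system.
\end{thm}

\begin{proof}
Fix $J$ so large that Lemma \ref{bath} holds and $|y (\theta)| \le r$ for all $\theta$.
Suppose that, along a sequence $R \to \infty$, the manifold $X_{J,R}$ has an ample polytope which is not unstable.
We will show that $\eta \le C/J$, which is false for large $J$.

Let $h^R, \theta^R$ be the data of this polytope given by Lemmas \ref{wedge} and \ref{classes}.
Let $V_R, E_R$ be the corresponding functions on $\cB_{\theta^R}$, and put $y^R := y (\theta^R)$.
Passing to a subsequence, we may assume $(h^R, \theta^R, y^R) \to (h, \theta, y^*)$, where $y^* = y (\theta)$.
Put $P^* := P (h - y^*)$, and let $f$ be the destabilizer on $P^*$ given by Lemma \ref{subsystem} (2).

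Let $dp_R$ be the probability measure on $\cB_{\theta^R}$ proportional to $V_R dy$, and let $\| \cdot \|$ be the norm of $L^2 (dp_R)$.
For a function $F$ of $y$, we denote by $F^{\mathrm{aff}}$ its first order Taylor polynomial at $y^R$.

\textit{Step 1: fluctuations of the bath.}
For a large constant $R_0$ depending on $J$, we can write
\[ V_R = \psi_R \, e^{(R - R_0) \Phi_{\theta^R}}, \]
where $\psi_R$ is a product of powers of all the functions $y_a, b_0, \ldots, b_J$ with exponents at least $2$ and independent of $R$.
(The exponent of $b_0$ is $d-2$.)
On $\cB_{\theta^R}$ we have $y_a \le 1$, and hence $-\nabla^2 \Phi_{\theta^R} \ge \mathrm{Id}$.

Put $\xi := \sqrt{R} (y - y^R)$.
The density of $\xi$ is proportional to
\[ \psi_R (y) \exp \big( (R - R_0) (\Phi_{\theta^R} (y) - \Phi_{\theta^R} (y^R)) \big). \]
For $R \ge 2R_0$ the exponential is at most $e^{-|\xi|^2/4}$.
The whole expression converges pointwise to a positive multiple of the centered Gaussian density with covariance $(-\nabla^2 \Phi_\theta (y^*))^{-1} \le C J^{-2} \mathrm{Id}$.
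By dominated convergence, the law of $\xi$ converges to this Gaussian together with all moments.
In particular
\begin{equation}
\label{fourth moment}
\limsup_{R \to \infty} R \, \big\| |y - y^R|^2 \big\| \le C J^{-2}.
\end{equation}

For fixed $\xi$, the function $R^{-1} (E_R - E_R^{\mathrm{aff}})$ converges to $\frac{1}{2} \nabla^2 \Psi_\theta (y^*) (\xi, \xi)$.
We also have
\[ \psi_R \cdot (E_R - E_R^{\mathrm{aff}})^2 \le C_J R^4 |y - y^R|^4 = C_J R^2 |\xi|^4 \]
on $\cB_{\theta^R}$.
Indeed, this holds near $y^R$ by Taylor's formula, and away from $y^R$ because $\psi_R E_R^2 \le C_J R^4$.
Dominated convergence and Lemma \ref{bath} now give
\begin{equation}
\label{energy fluctuation}
\limsup_{R \to \infty} R^{-1} \| E_R - E_R^{\mathrm{aff}} \| \le C J^3 \cdot J^{-2} = C J.
\end{equation}

\textit{Step 2: the test function.}
Let
\[ g_R (x, y) = f (x) - \lambda_R (x) - \langle \kappa_R, y - y^R \rangle \]
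be obtained from $f$ by subtracting its orthogonal projection to affine functions of $(x, y)$, with respect to the measure $1_{P (h^R - y)} (x) \, dx \, dp_R (y)$.
Here $\lambda_R$ is affine and $\kappa_R \in \R^d$.

In the variables $(x, \xi)$, this measure converges with all moments to the product of $1_{P^*} dx$ and the Gaussian.
So the Gram matrix of the functions $1, x_i, \xi_a$ has a nondegenerate limit, and their inner products with $f$ tend to zero.
Hence $\lambda_R \to 0$.

Consider the marginal
\[ G_R (y) := \int_{P (h^R - y)} g_R \, dx = I_{f - \lambda_R} (h^R - y) - \langle \kappa_R, y - y^R \rangle I_1 (h^R - y). \]
For large $R$, we have
\[ |G_R - G_R^{\mathrm{aff}}| \le C (1 + |\kappa_R|) |y - y^R|^2 \quad \text{on } \cB_{\theta^R}. \]
For $|y - y^R| \le r$ this follows from Lemma \ref{subsystem} (1).
Elsewhere it holds because $G_R$ and $G_R^{\mathrm{aff}}$ are bounded by $C (1 + |\kappa_R|)$.
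By construction $G_R$ is orthogonal in $L^2 (dp_R)$ to affine functions of $y$, so that
\begin{equation}
\label{Pythagoras}
\| G_R \|^2 + \| G_R^{\mathrm{aff}} \|^2 = \| G_R - G_R^{\mathrm{aff}} \|^2 \le C (1 + |\kappa_R|)^2 \big\| |y - y^R|^2 \big\|^2.
\end{equation}

The covariance of $\xi$ has a positive definite limit, and hence $|\nabla G_R (y^R)| \le C_J \sqrt{R} \, \| G_R^{\mathrm{aff}} \|$.
By \eqref{fourth moment} and \eqref{Pythagoras}, this is at most $C_J (1 + |\kappa_R|)/\sqrt{R}$.
On the other hand,
\[ \nabla G_R (y^R) = -\nabla I_{f - \lambda_R} (h^R - y^R) - I_1 (h^R - y^R) \kappa_R. \]
By Lemma \ref{subsystem} (1), it follows that $|\kappa_R| \le C$ for large $R$, with $C$ independent of $J$.
Using \eqref{fourth moment} and \eqref{Pythagoras} once more, we obtain
\begin{equation}
\label{marginal estimate}
\limsup_{R \to \infty} R \| G_R \| \le C J^{-2}.
\end{equation}

\textit{Step 3: the energy.}
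The function $g_R$ is piecewise affine and convex, and our polytope is not unstable.
So Lemma \ref{wedge} (2) gives
\[ 0 \le \int \Big( \int_{\partial P (h^R - y)} g_R d\sigma \Big) dp_R (y) + \int E_R G_R \, dp_R. \]
The inner integral in the first term is uniformly bounded.
Since $\lambda_R \to 0$, $\kappa_R$ is bounded and $dp_R$ concentrates at $y^*$, the first term converges to $\int_{\partial P^*} f d\sigma \le -\eta$.
By orthogonality, the second term satisfies
\[ \Big| \int E_R G_R \, dp_R \Big| = \Big| \int (E_R - E_R^{\mathrm{aff}}) G_R \, dp_R \Big| \le \| E_R - E_R^{\mathrm{aff}} \| \cdot \| G_R \|. \]
By \eqref{energy fluctuation} and \eqref{marginal estimate}, its upper limit is at most $C/J$.
Therefore $\eta \le C/J$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main Fano}]
Let $Z$ be the threefold of a balanced fan in Theorem \ref{main convex}.
Choose $J$ and then $R$ so that both Proposition \ref{Fano} and Theorem \ref{heat bath} apply.
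For every $k \ge 0$, the toric manifold $X_{J,R} \times \mathbb{P}^k$ is Fano.
It has no extremal metric by Lemma \ref{product} and Proposition \ref{obstruction}.
\end{proof}

The dimension of $X_{J,R}$ is very large, and our argument gives no explicit bound for it.
We leave the following open.

\begin{quest}
What is the least dimension of a toric Fano manifold without extremal metrics?
\end{quest}

\end{document}
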